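# Axiom A diffeomorphisms with cycles and the entropy conjecture

Claude

*Autonomous unpublished manuscript*

**Table of Contents**

Chapter 1. Introduction
- 1.1. Introduction to the entropy conjecture for Axiom A diffeomorphisms
- 1.2. Finite hyperbolic nonwandering sets. The contents of the paper
- 1.3. Terminology

Chapter 2. Handlebodies
- 2.1. Engulfing in dimension five
- 2.2. Sliding handles in $\mathbf R^3$

Chapter 3. Plugs
- 3.1. Basic definitions and constructions
- 3.2. The model plug and its mirror image
- 3.3. Steering the delayed orbits

Chapter 4. Trapping a 2-handlebody
- 4.1. The set $Z$ and the function $\psi$
- 4.2. Attaching the handles
- 4.3. End of the proof

Chapter 5. The entropy conjecture in the presence of cycles
- 5.1. Diffeomorphisms of $X\times S^1$
- 5.2. Dimension at least five
- 5.3. Dimension at most four

References

# Chapter 1. Introduction

## 1.1. Introduction to the entropy conjecture for Axiom A diffeomorphisms

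### 1.1.1. The nonwandering set

Let $f$ be a $C^1$ diffeomorphism of a closed manifold $M$. A point is *nonwandering* if each of its neighborhoods $U$ meets $f^n(U)$ for some $n\geq1$. These points form a compact invariant set $\Omega(f)$. It carries the topological entropy: $h(f)=h(f|\Omega(f))$, see [1].

One says that $f$ satisfies *Axiom A* if $\Omega(f)$ is hyperbolic and the periodic points are dense in it. In that case $\Omega(f)$ splits into finitely many basic sets. A *cycle* is a cyclic sequence of basic sets in which the unstable set of each member meets the stable set of the next outside $\Omega(f)$.

The simplest instance of Axiom A is a nonwandering set made of finitely many hyperbolic fixed points. The entropy is then zero.

### 1.1.2. The entropy conjecture

Let $\rho(f)$ be the spectral radius of $f_*$ on $H_*(M;\mathbf R)$. In 1974 M. Shub [11] conjectured that

$$h(f)\geq\log\rho(f).\tag{EC}$$

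For Morse–Smale diffeomorphisms all eigenvalues of $f_*$ are roots of unity, see [13]. M. Shub and R. Williams [14], and D. Ruelle and D. Sullivan [10], proved (EC) for Axiom A diffeomorphisms *without cycles*. D. Fried and M. Shub [3] studied the conjecture under hypotheses on the chain recurrent set. A. Manning [6] proved the inequality for the action on $H_1$, for every continuous map. Y. Yomdin [19] proved (EC) for $C^\infty$ maps. G. Liao, M. Viana and J. Yang [5] proved it for $C^1$ diffeomorphisms away from homoclinic tangencies.

In the other direction, Lipschitz counterexamples have long been known, see [11]. Recently OpenAI [8] constructed a noninvertible $C^1$ map violating (EC). Its nonwandering set contains a circle of periodic points. The invertible case is recorded as open in [17].

### 1.1.3. The problem of cycles

The absence of cycles provides a filtration of $M$, and the filtration reduces the action on homology to contributions of the individual basic sets. With cycles this reduction is not available. Two special cases of the conjecture are therefore left over from [10], [14].

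**Question A.** Does (EC) hold for all Axiom A diffeomorphisms?

**Question B.** Does (EC) hold at least when $\Omega(f)$ is finite and hyperbolic?

Both occur in the entry on Shub's conjecture in R. Bowen's notebook of problems [2] (we cite this entry from memory). A counterexample to the general conjecture need not say anything about them, since zero entropy is compatible with very complicated recurrence. In Question B the opposite is true: for any neighborhood of the finite set $\Omega(f)$, the time that an orbit spends outside it is uniformly bounded.

## 1.2. Finite hyperbolic nonwandering sets. The contents of the paper

### 1.2.1. The contents of the paper

We answer both questions in every dimension and in every finite smoothness class. The main result is the following.

**Theorem (Ch. 5, Th. 5.2).** *Let $X$ be a closed simply connected smooth $4$-manifold, $g$ an orientation-preserving diffeomorphism of $X$, and $1\leq r<\infty$. Then $g\times\mathrm{id}$ is isotopic to a $C^r$ diffeomorphism of $X\times S^1$ whose nonwandering set consists of $24$ hyperbolic fixed points.*

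There is no restriction on the action of $g$ on $H_2(X)$. This gives a negative answer to both questions from dimension five on.

**Theorem (Ch. 5, Th. 5.3).** *For every $n\geq5$ there is a closed $n$-manifold $M$ with the following property. For every finite $r$ and every $C$, there is a $C^r$ diffeomorphism $f$ of $M$ such that $\Omega(f)$ consists of finitely many hyperbolic fixed points and $\rho(f)>C$.*

In particular (EC) fails for these diffeomorphisms, and the no-cycle hypothesis cannot be removed from the theorem of Shub–Williams and Ruelle–Sullivan. By Yomdin's theorem one cannot take $r=\infty$. The bound on the dimension is also sharp, by the next statement, which is an easy consequence of known results.

**Proposition (Ch. 5, Prop. 5.5).** *In dimension at most $4$, (EC) holds for every $C^1$ diffeomorphism whose nonwandering set is hyperbolic or finite.*

Chapter 2 contains two topological tools, and Chapter 3 the local dynamical construction. They are combined in Chapter 4, which is the central part of the argument. The theorems are deduced in Chapter 5.

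### 1.2.2. First step of the proof

Let $\theta:\Sigma\to S^1$ be the mapping torus of $g$. Then $\Sigma\times S^1$ is the mapping torus of $g\times\mathrm{id}$. We look for a flow on $\Sigma\times S^1$ with a global cross-section, in which no orbit can make a full turn in the direction of the second factor.

For this we need a barrier: a flow on $\Sigma\times[0,1]$ that enters through the bottom and leaves through the top, but has no orbit joining the two. Its nonwandering set must consist of finitely many hyperbolic closed orbits, *all turning in the positive $\theta$-direction*.

This last requirement is the source of the difficulty. In F. W. Wilson's plug [18] the closed orbits turn in opposite directions, and their effects on passing orbits cancel. Here the effects add up. An orbit that narrowly escapes being trapped is carried around the $\theta$-circle a great many times.

### 1.2.3. Outline of the proof of the main theorem

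The $5$-manifold $\Sigma$ is the union of a thickened $2$-skeleton and a thickened dual $2$-skeleton. Using time reversal, it is enough to trap one thickened $2$-complex. By engulfing, we may take this complex to be a circle with $2$-spheres attached, the spheres generating $\pi_2(\Sigma)=H_2(X)$.

We first trap a neighborhood of the circle. What survives of each sphere is a disc with an infinitely long cylindrical tail that winds in the $\theta$-direction. If nothing more is done, the tails accumulate on tori, and the closure of the surviving set is in general still homotopically essential.

We therefore steer the tails along the mapping torus $Z$ of a $3$-dimensional handlebody, whose first homology is a copy of $H_2(X)$ with the same monodromy. The relations that $Z$ imposes on the boundary circles of the discs are then exactly the relations that hold among the spheres. Consequently the union of $Z$ and the discs can be deformed into a circle. A second engulfing moves it into a solid torus, where it is trapped.

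The steering uses a function whose derivatives grow exponentially with the delay. We insert it, with exponentially small amplitude, between two saddles, and the second saddle amplifies it. This is the only place where infinite smoothness is lost.

### 1.2.4. Further remarks

Plugs and their mirror images are due to Wilson [18]. Small, rapidly oscillating perturbations at a tangency go back to M. Misiurewicz [7]. The idea of violating (EC) by storing an exponentially small prediction and amplifying it during a long delay is that of [8]. Proposition 3.4 implements this idea invertibly, with hyperbolic closed orbits. Proposition 2.2 is a smooth special case of the engulfing theorems of Stallings and Hirsch–Zeeman [15], [4], and we include a proof. The moves in Lemma 2.3 are classical, see for example [9].

## 1.3. Terminology

*Smooth* means $C^\infty$, and $S^1=\mathbf R/\mathbf Z$. An integer $r\geq1$ is fixed throughout. The open and closed balls of radius $R$ about $0$ in $\mathbf R^3$ are denoted by $B(R)$ and $D(R)$.

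A *2-handlebody* in a $5$-manifold is a compact $5$-dimensional submanifold built from handles of index at most $2$. Corners are rounded when necessary. A compact set *can be moved into* an open set $U$ if some smooth diffeomorphism isotopic to the identity carries it into $U$.

In Chapters 3 and 4, $X$ and $g$ are as in Theorem 5.2, and
$$\Sigma=(X\times\mathbf R)/\big((x,t+1)\sim(g(x),t)\big).$$
We write $\theta:\Sigma\to S^1$ for the projection and $v=\partial_t$ for the suspension field, so that $d\theta(v)=1$. We have $\pi_1(\Sigma)=\mathbf Z$. Preimages in the universal cover $\widetilde\Sigma=X\times\mathbf R$ carry a tilde, and their homology groups are modules over $\Lambda=\mathbf Z[\pi_1(\Sigma)]$. As an abelian group, $H_2(\widetilde\Sigma)=H_2(X)$ is free of finite rank $q$.

After an isotopy, $g$ is the identity on a $4$-ball. This gives an open subset of $\Sigma$ with coordinates $(\theta,y,w)\in S^1\times\mathbf R\times\mathbf R^3$. Set
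$$P=S^1\times[-3,3]\times D(11).$$
For $E\subset S^1\times\mathbf R^3$ and $I\subset\mathbf R$, we write $E\times I$ for $\{(\theta,y,w):(\theta,w)\in E,\ y\in I\}$.

Proofs end with $\square$, and definitions and remarks with $\triangle$.

# Chapter 2. Handlebodies

## 2.1. Engulfing in dimension five

In this section $\Sigma$ may be any closed connected smooth $5$-manifold.

**Definition 2.1.** An open set $U\subset\Sigma$ is *full* if it is connected and $\pi_1(U)\to\pi_1(\Sigma)$ is onto. Every path with ends in $U$ is then homotopic, relative to its ends, to a path in $U$. $\triangle$

**Proposition 2.2.** *Let $U$ be full, and let $H\subset\Sigma$ be a 2-handlebody whose inclusion is homotopic to a map into $U$. Then $H$ can be moved into $U$.*

*Proof.* Let $H_1$ be the union of the handles of index $0$ and $1$. It is a regular neighborhood of a graph $\Gamma$. Let $\Delta$ be the union of the core discs of the $2$-handles. Since $H$ can be moved into any neighborhood of $H_1\cup\Delta$, it suffices to move $H_1\cup\Delta$ into $U$.

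*Step 1. The graph.* In dimension $5$, a generic homotopy of finitely many points or arcs is an isotopy. Apply this first to the vertices and then to the edges of $\Gamma$, and use isotopy extension. After an ambient isotopy we may assume that $\Gamma\subset U$ and that the given homotopy is stationary on $\Gamma$. Shrink $H_1$ towards $\Gamma$ until $H_1\subset U$. Since $H_1$ deformation retracts to $\Gamma$, the homotopy can be taken stationary on $H_1$.

The graph $\Gamma$ has codimension $4$. Hence maps of complexes of dimension at most $3$, into $\Sigma$ or into $U$, can be pushed off $\Gamma$ and then out of the interior of $H_1$. We obtain a homotopy
$$j_t:\Delta\to\Sigma,\qquad 0\leq t\leq1,$$
which is stationary near $\partial\Delta$ and keeps the interior of $\Delta$ outside $H_1$. Here $j_0$ is the inclusion and $j_1(\Delta)\subset U$. Put $E_t=H_1\cup j_t(\Delta)$.

*Step 2. General position.* Non-injective linear maps $\mathbf R^2\to\mathbf R^5$ have codimension $4$, while $\dim(\Delta\times[0,1])=3$. So for a generic homotopy every $j_t$ is an immersion. Moreover $j_t$ is an embedding except at finitely many times in $(0,1)$, at each of which two sheets pass transversally through one another at a single point.

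Between these times $E_t$ changes by an ambient isotopy. Also $E_1\subset U$. It remains to prove the following for an exceptional time $t_0$: if $E_t$ can be moved into $U$ for $t$ slightly greater than $t_0$, then so can $E_{t_0}$. Indeed, since $U$ is open, the same then holds for $t$ slightly less than $t_0$.

*Step 3. Passing a double point.* Up to ambient isotopy, $E_t$ for $t$ near $t_0$ differs from $E_{t_0}$ only in a chart $\mathbf R^2\times\mathbf R^2\times\mathbf R$. In this chart it consists of the two sheets
$$\mathbf R^2\times0\times0,\qquad \{(0,x,(t-t_0)\mu(x)):x\in\mathbf R^2\},$$
where $\mu:\mathbf R^2\to[0,1]$ has compact support and equals $1$ near $0$. Fix $t=t_0+\varepsilon$. We are free to replace $U$ by its image under an ambient isotopy, so assume $E_t\subset U$.

The arc $\alpha=0\times0\times[0,\varepsilon]$ has its ends in $U$. Since $U$ is full, $\alpha$ can be deformed into $U$ by a homotopy that is stationary near the ends. As in Step 1, the homotopy can be made to avoid $H_1$. By general position it is an isotopy, and its moving part misses $j_t(\Delta)$, because $2+2<5$. It therefore extends to an ambient isotopy fixing $E_t$. Replacing $U$ once more, we get $E_t\cup\alpha\subset U$.

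Now replace the second sheet of $E_t$ by the graph of $\varepsilon(\mu(x)-\mu(x/\delta))$. For small $\delta$ the resulting set lies in $U$, since its new points are close to $\alpha$. This set is ambient isotopic to $E_{t_0}$: push the second sheet of $E_{t_0}$ along the last coordinate by the function just written. The function vanishes near $x=0$, so the push can be made without moving the first sheet. $\square$

## 2.2. Sliding handles in $\mathbf R^3$

Let $F_0$ be the half-ball $\{w\in D(8):w_3\leq0\}$, with its edge rounded outside $D(7)$. Attach $q$ thin $1$-handles to its flat face. Their cores are to be arches lying over straight segments of that face, contained in $B(1)$ and in disjoint vertical round cylinders. Denote the resulting handlebody by $F$. The handles give a basis $x_1,\dots,x_q$ of the free group $\pi_1(F)$, and hence of $H_1(F)$.

**Lemma 2.3.** *For every $A\in GL(q,\mathbf Z)$ there is a smooth isotopy $k_t$ of $\mathbf R^3$, with compact support in $B(1)$, such that $k_0=\mathrm{id}$, $k_1(F)=F$, and $k_1$ induces $A$ on $H_1(F)$.*

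*Proof.* The matrices obtained in this way form a group. Rotating the $i$-th arch by $\pi$ about its vertical axis gives $x_i\mapsto-x_i$ and fixes the other basis elements.

Next let $j\neq i$. Raise the $i$-th arch so that it consists of two vertical legs and a horizontal bar above all the other arches. Drag one of its feet along the flat face to the $j$-th handle, over the upper side of that handle, and back along the flat face to its starting point, never passing under an arch. Then lower the arch to its original position. This is a loop of embedded handlebodies, and it is covered by an ambient isotopy supported in $B(1)$. It gives $x_i\mapsto x_i\pm x_j$ and fixes the other basis elements.

These matrices generate $GL(q,\mathbf Z)$. $\square$

# Chapter 3. Plugs

## 3.1. Basic definitions and constructions

We denote by $s$ the second coordinate on $\Sigma\times\mathbf R$, and think of it as height.

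**Definition 3.1.** A *plug* for $(\Sigma,\theta)$ is a $C^r$ vector field $V$ on $\Sigma\times\mathbf R$, equal to $\partial_s$ for large $|s|$, with the following two properties.

- **(P1)** The nonwandering set of $V$ is a finite union of hyperbolic closed orbits, and $\int d\theta=1$ over each of them.
- **(P2)** There is a smooth function $c:\mathbf R\to(0,\infty)$ such that $(d\theta+c(s)\,ds)(V)>0$ everywhere.

For $x\in\Sigma$, consider the orbit through $(x,s)$ with $s$ very negative. If its height tends to $+\infty$, it eventually runs along a line $\{x'\}\times\mathbf R$, and we put $\operatorname{hol}_V(x)=x'$. Otherwise we say that $V$ *traps* $x$. The partially defined map $\operatorname{hol}_V$ is the *holonomy* of $V$. Unlike Wilson, we do not require it to be the identity. $\triangle$

**Lemma 3.2.**

1. *Let $V$, $V'$ be plugs, and let $V*V'$ be obtained by placing a translate of $V'$ above $V$. Then $V*V'$ is a plug with holonomy $\operatorname{hol}_{V'}\circ\operatorname{hol}_V$. Its closed orbits are those of $V$ and of $V'$.*
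2. *Let $\xi_s$ be a $C^r$ time-dependent vector field on $\Sigma$, vanishing for large $|s|$. Then $\partial_s+\xi_s$ is a plug without closed orbits. Its holonomy is the final map of the isotopy generated by $\xi_s$.*
3. *Let $V$ be a plug for $(\Sigma,-\theta)$, and let $R(x,s)=(x,-s)$. Then $\overline V=-R_*V$ is a plug for $(\Sigma,\theta)$ with the same number of closed orbits, and $\operatorname{hol}_{\overline V}=\operatorname{hol}_V^{-1}$.*

*Proof.* 1) A level $\Sigma\times\{s\}$ between the two plugs is crossed only upwards. An orbit segment that begins and ends on one side of it therefore stays on that side, which gives (P1). Between the plugs the field is $\partial_s$, so there the two functions $c$ can be joined by any positive function.

2) The height increases along all orbits, so there are no nonwandering points. A large constant $c$ gives (P2).

3) The orbits of $\overline V$ are the reflected orbits of $V$, run backwards. This gives (P1) and the formula for the holonomy. For (P2) use the function $c(-s)$. $\square$

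## 3.2. The model plug and its mirror image

Choose smooth compactly supported functions with values in $[0,1]$ as follows.

- Even functions $a(y)$, $a_1(y)$, supported in $(-3,3)$, with $a=1$ on $[-1,1]$.
- Functions $e(w)$, $e_1(w)$, supported in $B(11)$, with $e=1$ on $D(10)$.
- Functions $\beta(s)$, $\beta_1(s)$, such that $1-2\beta$ vanishes only at $s=-1$ and $s=0$, has negative derivative at $-1$, and equals $s$ on $[-\frac12,\frac12]$.

We require $a_1$, $e_1$, $\beta_1$ to equal $1$ near the supports of $a$, $e$, $\beta$ respectively. Put
$$\kappa=a_1(y)e_1(w)\beta_1(s),\qquad b=1-2a(y)e(w)\beta(s).$$
Then
$$b\geq1-2\kappa.\tag{3.1}$$
For $K\geq1$ define
$$V_K=\kappa\,(\partial_\theta-y\,\partial_y-K\,w\cdot\partial_w)+b\,\partial_s,$$
and extend it by $\partial_s$ outside $P\times\mathbf R$.

**Lemma 3.3.** *The field $V_K$ is a plug with two closed orbits. There is a smooth strictly increasing function $Y:[0,\infty)\to(0,\infty)$, independent of $K$, with the following properties.*

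1. *$Y(z)\geq z$, with equality on a neighborhood of $[3,\infty)$.*
2. *With $y_0=Y(0)$, the plug traps $P_0=S^1\times[-y_0,y_0]\times D(10)$.*
3. *For $z>0$ and $|w|\leq10$,*
$$\operatorname{hol}_{V_K}(\theta,Y(z),w)=(\theta+\tau,\ z,\ e^{-K\tau}w),\qquad \tau=\tau(z)=\log\frac{Y(z)}z.\tag{3.2}$$

*Proof.* By (3.1), $(d\theta+\frac12ds)(V_K)=\kappa+b/2\geq\frac12$. This is (P2).

The function $y^2+|w|^2$ does not increase along orbits, and it decreases strictly where $\kappa>0$ and $(y,w)\neq0$. An orbit meeting that region is therefore wandering. Any other orbit with $(y,w)\neq0$ is a vertical line, and is wandering too.

On $\{y=0,\ w=0\}$ we have $\dot s=1-2\beta(s)$. There are closed orbits of period $1$ at $s=-1$ and $s=0$, and $\dot\theta=1$ on both. Their transverse exponents are $-1,-K,-K,-K$ and $-2\beta'(s)$. So the first is a sink and the second is a hyperbolic saddle. The points with $-1<s<0$ lie in the basin of the sink. The orbits with $s<-1$ or $s>0$ reach the region where $|s|$ is large. All these points are wandering, which proves (P1).

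The region $|w|\leq10$ is forward invariant. In it, $(y,s)$ obeys the planar system
$$\dot y=-a_1(y)\beta_1(s)\,y,\qquad \dot s=1-2a(y)\beta(s),\tag{3.3}$$
which does not involve $K$. Along a backward half-orbit in $\{y>0\}$ the coordinate $y$ is bounded, because $\dot y=0$ for $y\geq3$. Since $\dot y=-\kappa y$, the integral $\int\kappa\,dt$ over this half-orbit is finite. By (3.1), $s\to-\infty$ along it.

In particular, the orbit leaving at the top with $y=z>0$ has entered at the bottom, with some value $y=Y(z)\geq z$. As a Poincaré map, $Y$ is a smooth embedding of $(0,\infty)$. It is the identity near $[3,\infty)$, so it is increasing.

To study $Y$ near $0$, note that (3.3) reads $\dot y=-y$, $\dot s=s$ for $|y|\leq1$, $|s|\leq\frac12$. For small $z$, the map $Y$ is the composition of three backward transitions:

- from the top to the segment $\{s=\frac12\}$, along orbits near $y=0$;
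- from $(u,\frac12)$ to $(1,u/2)$;
- from the segment $\{y=1\}$ near $s=0$ to the bottom.

The first is a local diffeomorphism fixing $0$, the second is linear, and the third is a local diffeomorphism with positive values. Hence $Y$ extends smoothly to $0$, with $Y(0)=y_0>0$.

The sign of $y$ is constant along orbits. Entering values in $(0,y_0]$ are not of the form $Y(z)$ with $z>0$, so they are trapped. By symmetry so are those in $[-y_0,0)$. The value $y=0$ is trapped by the sink. This proves 2).

Finally, along a passing orbit $\int\kappa\,dt=\log(Y(z)/z)$. Integrating $\dot\theta=\kappa$ and $\dot w=-K\kappa w$ gives (3.2). $\square$

The *mirror image* of $V_K$ is
$$V_K^*=\kappa(y,w,-s)\,(\partial_\theta+y\,\partial_y+K\,w\cdot\partial_w)+b(y,w,-s)\,\partial_s,$$
again extended by $\partial_s$. In our coordinates it is the image of $-V_K$ under $(\theta,y,w,s)\mapsto(-\theta,y,w,-s)$. So it is a plug with two closed orbits, and for $z>0$, $|w|\leq10$,
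$$\operatorname{hol}_{V_K^*}(\theta,\ z,\ e^{-K\tau}w)=(\theta+\tau,\ Y(z),\ w),\qquad\tau=\tau(z).\tag{3.4}$$
Thus $V_K^*$ undoes the contraction in $(y,w)$, but adds a second delay $\tau$ in $\theta$.

## 3.3. Steering the delayed orbits

**Proposition 3.4.** *Let $\psi:S^1\times[0,\infty)\to\mathbf R^3$ be smooth, with $|\psi|\leq2$ and $\psi(\theta,0)=0$. Suppose that, for some $C,\nu>0$, all partial derivatives of $\psi(\theta,T)$ of order at most $r$ are bounded by $Ce^{\nu T}$.*

*Then there is a plug $V_\psi$ with four closed orbits, equal to $\partial_s$ outside $(\operatorname{Int}P)\times\mathbf R$, which traps $P_0$ and satisfies*
$$\operatorname{hol}_{V_\psi}(\theta,y,w)=\big(\theta+T,\ y,\ w+\psi(\theta,T)\big)\tag{3.5}$$
*for $y_0<y\leq3$ and $|w|\leq8$. Here $T=T(y)\geq0$.*

*Proof.* Choose $K>2\nu+r$. Define $\Psi:S^1\times\mathbf R\to\mathbf R^3$ by
$$\Psi(\theta,z)=e^{-K\tau(z)}\,\psi\big(\theta-\tau(z),\,2\tau(z)\big)\quad\text{for }z>0,\qquad \Psi(\theta,z)=0\quad\text{for }z\leq0.$$
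This function is smooth for $z\neq0$, and it vanishes for $z$ in a neighborhood of $[3,\infty)$.

Since $Y$ is smooth and positive on $[0,3]$, we have, for $0<z\leq3$,
$$z/3\leq e^{-\tau(z)}\leq z/y_0,\qquad \tau^{(j)}(z)=O(z^{-j})\quad(j\geq1).$$
By the chain and product rules, each partial derivative of $\Psi$ of order $j\leq r$ is $O(z^{K-2\nu-j})$ as $z\to0^+$, uniformly in $\theta$. All these derivatives tend to $0$. Hence $\Psi$ is of class $C^r$.

Let $\sigma(s)\geq0$ be a smooth compactly supported function with integral $1$. By Lemma 3.2, the field
$$S=\partial_s+\sigma(s)\,e(w)\,\Psi(\theta,y)\cdot\partial_w$$
is a plug without closed orbits. Its holonomy sends $(\theta,y,w)$ to $(\theta,y,w+\Psi(\theta,y))$ whenever $|w|\leq8$. Set
$$V_\psi=V_K*S*V_K^*.$$

The first factor traps $P_0$. Let $y=Y(z)$ with $z>0$, let $|w|\leq8$, and put $\tau=\tau(z)$. By (3.2) and (3.4), the three holonomies act in turn as follows:
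$$\begin{aligned}(\theta,y,w)&\mapsto(\theta+\tau,\ z,\ e^{-K\tau}w)\\ &\mapsto\big(\theta+\tau,\ z,\ e^{-K\tau}(w+\psi(\theta,2\tau))\big)\\ &\mapsto\big(\theta+2\tau,\ y,\ w+\psi(\theta,2\tau)\big).\end{aligned}$$
Formula (3.4) applies in the last step because $|w+\psi|\leq10$. This is (3.5) with $T=2\tau$. $\square$

# Chapter 4. Trapping a 2-handlebody

The plug $V_K$ traps a solid torus. A 2-handlebody in $\Sigma$ cannot in general be moved into a solid torus, because it may carry all of $\pi_2(\Sigma)$. This chapter shows that it can nevertheless be trapped.

**Theorem 4.1.** *For every 2-handlebody $H\subset\Sigma$ there is a plug with six closed orbits that traps all points of $H$.*

The proof occupies the rest of the chapter.

## 4.1. The set $Z$ and the function $\psi$

Let $k_t$, $0\leq t\leq1$, be an isotopy as in Lemma 2.3, parametrized so that $k_t=\mathrm{id}$ for $t\leq\frac12$ and $k_t=k_1$ for $t$ near $1$. Its velocity field $u_t$ extends $1$-periodically in $t$. Let $\varphi^T$ be the flow of $\partial_\theta+u_\theta$ on $S^1\times\mathbf R^3$. The set
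$$Z=\{(t\bmod1,\ k_t(w)):0\leq t\leq1,\ w\in F\}$$
is a compact $\varphi$-invariant $4$-manifold, namely the mapping torus of $k_1|F$. We have
$$[0,\tfrac12]\times F\subset Z,\qquad S^1\times(F\setminus B(1))\subset Z.\tag{4.1}$$

The infinite cyclic cover $\widetilde Z$ is diffeomorphic to $F\times\mathbf R$. A generator of the deck group acts on $H_1(\widetilde Z)=H_1(F)$ by $(k_1)_*^{\pm1}$. By Lemma 2.3 this matrix can be prescribed. We choose $k_t$ so that there is an isomorphism of $\Lambda$-modules
$$\iota:H_1(\widetilde Z)\longrightarrow H_2(\widetilde\Sigma).\tag{4.2}$$
Let $Z^+\subset S^1\times B(9)$ be $Z$ together with a closed outer collar.

Put $p=(0,0,-2)$ and $p'=(0,0,-4)$. Choose disjoint closed intervals $J_1,\dots,J_q\subset(0,\frac12)$, and let $J$ be their union. Choose a smooth map
$$\lambda:S^1\to\operatorname{Int}F\setminus\{p'\}$$
that equals $p$ outside $J$, and whose restriction to $J_i$ represents $x_i\in\pi_1(F,p)$. By (4.1), the graph of $\lambda$ lies in $Z$. Define $\psi$ by
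$$\varphi^T(\theta,\lambda(\theta))=\big(\theta+T,\ \lambda(\theta)+\psi(\theta,T)\big).\tag{4.3}$$

The field $u$ is supported in $B(1)$. Hence $|\psi|\leq2$, and $\psi(\theta,T)=0$ for $\theta\notin J$. Clearly $\psi(\theta,0)=0$. All derivatives of $u$ are bounded, so by Gronwall's inequality the derivatives of the flow of order at most $r$ grow at most exponentially in $T$. Thus $\psi$ satisfies the hypotheses of Proposition 3.4.

**Lemma 4.2.** *There are an open set $O\subset S^1\times D(8)$ and disjoint smoothly embedded circles*
$$\gamma_1,\dots,\gamma_q\subset O\cap\big((0,\tfrac12)\times\operatorname{Int}F\big)$$
*such that $\gamma_i$ represents $x_i$, and*
$$\big(\theta+T,\ w+\psi(\theta,T)\big)\in Z^+\quad\text{for all }(\theta,w)\in O,\ T\geq0.\tag{4.4}$$

*Proof.* Choose $\delta>0$ so small that the $\delta$-neighborhood of $\lambda(S^1)$ lies in $F$, and that $(\theta,w+w')\in Z^+$ whenever $(\theta,w)\in Z$ and $|w'|<\delta$. Let $O$ be the union of the three open sets
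$$O_1=\{|w-\lambda(\theta)|<\delta\},\qquad O_2=\{|w-p'|<1\},\qquad O_3=\{\theta\notin J,\ w\in\operatorname{Int}F\setminus D(1)\}.$$

On $O_1$, (4.4) follows from (4.3) and the invariance of $Z$. On $O_2$, the point $w+\psi$ is at distance less than $3$ from $p'$. It therefore lies in $F\setminus B(1)$, and (4.1) applies. On $O_3$ we have $\psi=0$, and (4.1) applies again.

Let $J_i'\subset(0,\frac12)$ be disjoint closed intervals with $J_i\subset\operatorname{Int}J_i'$. Form $\gamma_i$ from the graph of $\lambda|J_i'$, the segment $J_i'\times\{p'\}$, and the two segments $\partial J_i'\times[p,p']$, and smooth the corners. These pieces lie in $O_1$, $O_2$ and $O_3$ respectively. $\square$

Taking $T=0$ in (4.4) shows that $O\subset Z^+$.

## 4.2. Attaching the handles

Since $\widetilde P$ is contractible, we may identify $H_2(\widetilde\Sigma,\widetilde P)$ with $H_2(\widetilde\Sigma)$. Fix a lift $\widetilde\gamma_i\subset\widetilde Z$ of each $\gamma_i$.

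The circle $\gamma_i\times\{3\}$ is null-homotopic in the face $\{y=3\}$ of $P$. Every element of $\pi_2(\Sigma)=H_2(\widetilde\Sigma)$ is represented by a sphere missing $P$, because $P$ is a regular neighborhood of a circle. Adding a suitable sphere to a null-homotopy, we obtain a disc $D_i$ in $\Sigma\setminus\operatorname{Int}P$ with boundary $\gamma_i\times\{3\}$, whose lift along $\widetilde\gamma_i\times\{3\}$ satisfies
$$[\widetilde D_i]=\iota[\widetilde\gamma_i]\quad\text{in }H_2(\widetilde\Sigma,\widetilde P).\tag{4.5}$$

By general position in dimension $5$, we may take the $D_i$ smoothly embedded and pairwise disjoint, meeting $P$ only along their boundaries and transversally to the face. Thicken them to disjoint $2$-handles $G_i\subset\Sigma\setminus\operatorname{Int}P$, whose attaching regions $G_i\cap P$ lie in $O\times\{3\}$. Define
$$N=P_0\cup(O\times[0,3])\cup\bigcup_iG_i,\qquad H'=(Z^+\times[0,3])\cup\bigcup_iG_i.$$
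We shall feed $N$ into the plug $V_\psi$, and the points that survive will come out in $H'$.

**Lemma 4.3.** *Every 2-handlebody in $\Sigma$ can be moved into $\operatorname{Int}N$.*

*Proof.* The interior of $N$ contains the connected complex
$$Q=\big(S^1\times\{0\}\times D(8)\big)\cup\bigcup_i\big((\gamma_i\times[0,3])\cup D_i\big).$$
The inclusion $Q\subset\Sigma$ is an isomorphism on $\pi_1$. The image of $\pi_2(Q)=H_2(\widetilde Q)$ in $H_2(\widetilde\Sigma)$ contains the classes (4.5). These generate $H_2(\widetilde\Sigma)$, since the $[\widetilde\gamma_i]$ generate the module $H_1(\widetilde Z)$ and $\iota$ is onto.

Thus the pair $(\Sigma,Q)$ is $2$-connected, and every map of a $2$-complex into $\Sigma$ is homotopic to a map into $Q$. The component of $\operatorname{Int}N$ containing $Q$ is full. Now apply Proposition 2.2. $\square$

**Lemma 4.4.** *The set $H'$ can be moved into $\operatorname{Int}P_0$.*

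*Proof.* The handlebody $F$ has handles of index $0$ and $1$ only. Its mapping torus therefore has handles of index at most $2$, and $H'$ is a 2-handlebody.

Up to homotopy, $Z^+$ is a complex with one vertex, the $1$-cells $x_1,\dots,x_q$, one further $1$-cell in the $\theta$-direction, and $q$ two-cells. The handle $G_i$ adds a $2$-cell attached along $x_i$. Collapsing these added cells leaves a circle with $q$ two-cells attached by null-homotopic maps. Hence $H'$ is homotopy equivalent to a wedge of a circle and $2$-spheres, and $\pi_1(H')\to\pi_1(\Sigma)$ is an isomorphism.

We claim that $\pi_2(H')\to\pi_2(\Sigma)$ is zero. Put $E=Z^+\times[0,3]\subset P$. The $\Lambda$-module $H_2(\widetilde H',\widetilde E)$ is free on the discs $\widetilde D_i$. Consider the boundary map and the map induced by inclusion,
$$\partial:H_2(\widetilde H',\widetilde E)\to H_1(\widetilde E)=H_1(\widetilde Z),\qquad j:H_2(\widetilde H',\widetilde E)\to H_2(\widetilde\Sigma,\widetilde P).$$
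By (4.5), the maps $j$ and $\iota\circ\partial$ agree on the basis. Both are $\Lambda$-linear, so $j=\iota\circ\partial$. The map $\partial$ vanishes on the image of $H_2(\widetilde H')$, and hence so does $j$. This proves the claim.

It follows that the inclusion of $H'$ is homotopic to a map into the circle $S^1\times\{0\}\times\{0\}$. The set $\operatorname{Int}P_0$ contains this circle and is full. Now apply Proposition 2.2. $\square$

## 4.3. End of the proof

By Lemmas 4.3, 4.4 and 3.2, there are plugs $I$ and $I'$ without closed orbits such that
$$\operatorname{hol}_I(H)\subset N,\qquad \operatorname{hol}_{I'}(H')\subset P_0.$$
Consider the plug
$$V=I*V_\psi*I'*V_1,$$
where $V_1$ is the model plug with $K=1$. It has six closed orbits.

A point of $H$ arrives at $V_\psi$ as a point $x\in N$. There are three cases.

- If $x\in P_0$, it is trapped by $V_\psi$.
- If $x\in O\times(y_0,3]$, it leaves $V_\psi$ in $Z^+\times(y_0,3]$, by (3.5) and (4.4).
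- If $x\in G_i$, it passes through $V_\psi$ unchanged.

In the last two cases the point comes out in $H'$. It is then carried into $P_0$ by $I'$ and trapped by $V_1$. Theorem 4.1 is proved. $\square$

# Chapter 5. The entropy conjecture in the presence of cycles

## 5.1. Diffeomorphisms of $X\times S^1$

**Proposition 5.1.** *There is a plug with twelve closed orbits that traps every point of $\Sigma$.*

*Proof.* Cut $\Sigma$ along the level $5/2$ of a self-indexing Morse function. This gives $\Sigma=H_-\cup H_+$. Both parts are 2-handlebodies, the upper one by means of the dual handles.

Theorem 4.1 gives a plug $V_-$ for $(\Sigma,\theta)$ that traps $H_-$. The pair $(\Sigma,-\theta)$ is the mapping torus of $g^{-1}$, so the same theorem gives a plug $V_+$ for $(\Sigma,-\theta)$ that traps $H_+$.

By Lemma 3.2, the image of the holonomy of $\overline V_+$ is the domain of the holonomy of $V_+$. It is therefore disjoint from $H_+$, and so contained in $H_-$. Hence $\overline V_+*V_-$ traps every point. $\square$

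**Theorem 5.2.** *Let $X$ be a closed simply connected smooth $4$-manifold, $g$ an orientation-preserving diffeomorphism of $X$, and $1\leq r<\infty$. Then $g\times\mathrm{id}$ is $C^r$-isotopic to a $C^r$ diffeomorphism $f$ of $X\times S^1$ whose nonwandering set consists of $24$ hyperbolic fixed points.*

*Proof.* *Step 1. A periodic vector field.* Let $V$ be the plug of Proposition 5.1. After a translation, $V=\partial_s$ outside $\Sigma\times I$, where $I$ is a compact interval in $(0,l)$ for some $l$. Put $L=2l+1$. We call the intervals $I+jL$ and $I+l+jL$, $j\in\mathbf Z$, the *barriers*, and place a translate of $V$ over each of them.

Choose a smooth positive $L$-periodic function $c$ that satisfies (P2) over all barriers. Choose a smooth $L$-periodic function $m\geq0$, supported in $(2l,2l+1)+L\mathbf Z$, with
$$\int_0^Lm\,ds=\int_0^Lc\,ds.$$
Let $W$ be the field on $\Sigma\times\mathbf R$ equal to the translates of $V$ over the barriers, and to $\partial_s+m(s)v$ elsewhere. It descends to a $C^r$ field on $\Sigma\times(\mathbf R/L\mathbf Z)$.

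*Step 2. The nonwandering set.* A level outside the barriers is crossed only upwards, and no orbit goes from below a barrier to above it.

Let $z\in\Sigma\times\mathbf R$. There are two disjoint barriers in each period. So for small $\varepsilon$ the interval $(s(z)+\varepsilon,\ s(z)+L-\varepsilon)$ contains a whole barrier. Hence no orbit joins a sufficiently small neighborhood of $z$ to one of its translates by $jL$, $j\neq0$.

Consequently, if the image of $z$ in the quotient is nonwandering, then $z$ is nonwandering for $W$. As in Lemma 3.2, $z$ then lies on a closed orbit of one of the copies of $V$. The nonwandering set in the quotient thus consists of $24$ hyperbolic closed orbits, each with $\int d\theta=1$.

*Step 3. The cross-section.* Let $\eta(s)$ be a primitive of $c-m$. It is $L$-periodic. We have
$$(d\theta+d\eta)(W)>0$$
everywhere. Over the barriers this is (P2), since $m=0$ there. Elsewhere the left side equals $m+(c-m)=c$.

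Let $v^t$ be the flow of $v$, and let $\Phi(x,s)=(v^{\eta(s)}(x),s)$. This is a smooth diffeomorphism of $\Sigma\times(\mathbf R/L\mathbf Z)$, and $\theta\circ\Phi=\theta+\eta$. Hence $d\theta(\Phi_*W)>0$. Dividing $\Phi_*W$ by this positive $C^r$ function gives a $C^r$ field $W'$ with the same oriented orbits and with $d\theta(W')=1$.

Let $f$ be the time-one map of $W'$ on the fiber $\{\theta=0\}=X\times(\mathbf R/L\mathbf Z)$. Its nonwandering set is the intersection of this fiber with the nonwandering set of the flow. Each of the $24$ closed orbits meets the fiber exactly once, at a hyperbolic fixed point.

Finally, $d\theta$ takes the value $1$ on all the fields $(1-t)W'+tv$, $0\leq t\leq1$. Their time-one maps on the fiber form a $C^r$ isotopy from $f$ to $g\times\mathrm{id}$. $\square$

## 5.2. Dimension at least five

We use a theorem of C. T. C. Wall [16]. If $X'$ is a closed simply connected smooth $4$-manifold with indefinite intersection form, then every automorphism of the intersection form of $X'\#(S^2\times S^2)$ is induced by an orientation-preserving diffeomorphism.

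**Theorem 5.3.** *For every $n\geq5$ there is a closed $n$-manifold $M$ with the following property. For every finite $r$ and every $C$, there is a $C^r$ diffeomorphism $f$ of $M$ such that $\Omega(f)$ consists of finitely many hyperbolic fixed points and $\rho(f)>C$. In particular $f$ satisfies Axiom A and $h(f)=0$.*

*Proof.* Let $X=(S^2\times S^2)\#(S^2\times S^2)$. In a suitable basis its intersection form is $\begin{pmatrix}0&I_2\\I_2&0\end{pmatrix}$. This form is preserved by $A\oplus(A^{\mathsf T})^{-1}$ for every $A\in SL(2,\mathbf Z)$. Choose $A$ with an eigenvalue greater than $C$, and realize this automorphism by a diffeomorphism $g$. Theorem 5.2 gives the required $f$ on $M=X\times S^1$.

For $n\geq6$, let $f_0$ be a smooth north–south diffeomorphism of $S^{n-5}$ with two hyperbolic fixed points. Take $f\times f_0$ on $X\times S^1\times S^{n-5}$. Its nonwandering set lies in $\Omega(f)\times\Omega(f_0)$, and $\rho(f\times f_0)\geq\rho(f)$. $\square$

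**Remark 5.4.** The manifold can also be simply connected. Let $f_t$ be a $C^r$ isotopy equal to $f$ for $t$ near $0$ and to $g\times\mathrm{id}$ for $t$ near $1$. In $S^3\subset\mathbf C^2$ take disjoint standard tubular neighborhoods $S^1\times D^2$ of the circles $\{z_1=0\}$ and $\{z_2=0\}$. Define a diffeomorphism of $X\times S^3$ by $(x,s,d)\mapsto(f_{|d|}(x,s),d)$ over these neighborhoods, and by $g\times\mathrm{id}$ elsewhere. Compose it with the time-one map of the gradient flow of $|z_2|^2$ on $S^3$.

Under the composite, $|z_2|^2$ increases strictly off the two invariant copies of $X\times S^1$. Near these copies the map is the product of $f$ with a hyperbolic source or sink. So its nonwandering set consists of $48$ hyperbolic fixed points, while it acts on $H_2$ as $g_*$. $\triangle$

## 5.3. Dimension at most four

We use two known results. By Manning's theorem [6], the spectral radius of a continuous self-map of a closed manifold on $H_1(\,\cdot\,;\mathbf R)$ is at most $e^{h}$, where $h$ is its entropy. By a theorem of Shub and Sullivan [12], if $x$ is an isolated fixed point of every iterate of a $C^1$ map, then the fixed point indices of the iterates at $x$ are bounded.

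**Proposition 5.5.** *Let $f$ be a $C^1$ diffeomorphism of a closed manifold $M$ of dimension $d\leq4$. If $\Omega(f)$ is hyperbolic or finite, then $h(f)\geq\log\rho(f)$.*

*Proof.* Passing to an iterate, we may assume that $M$ is connected. Passing to the orientation cover preserves the entropy and the hypothesis, and does not decrease $\rho$. So we may also assume that $M$ is oriented.

Manning's theorem, applied to $f$ and to $f^{-1}$, together with Poincaré duality, bounds the spectral radius on $H_1$ and $H_{d-1}$ by $e^{h(f)}$. On $H_0$ and $H_d$ the spectral radius is $1$. This leaves only $H_2$ in the case $d=4$.

Let $L(f^n)$ denote the Lefschetz number. Suppose first that $\Omega(f)$ is hyperbolic. Then every fixed point of $f^n$ has index $\pm1$. Since $f|\Omega(f)$ is expansive, these fixed points form an $(n,\varepsilon)$-separated set, with $\varepsilon$ independent of $n$. Therefore
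$$\limsup_{n\to\infty}|L(f^n)|^{1/n}\leq e^{h(f)}.$$
If instead $\Omega(f)$ is finite, then $L(f^n)$ is bounded by the theorem of Shub and Sullivan, and the same inequality holds.

The trace of $f^n_*$ on $H_2$ differs from $L(f^n)$ by the traces in the other degrees, whose exponential growth rate is at most $h(f)$. Hence
$$\limsup_{n\to\infty}\big|\operatorname{tr}(f^n_*|H_2)\big|^{1/n}\leq e^{h(f)}.$$
The left side is the spectral radius of $f_*$ on $H_2$. $\square$

Thus, in each class $C^r$ with $1\leq r<\infty$, Questions A and B have a positive answer exactly in dimensions at most four.
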